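\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amssymb, enumerate, hyperref}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\newtheorem*{remi}{Remark}

\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\length}{length}
\newcommand{\N}{\mathbb N}
\newcommand{\CFS}{\mathcal{CFS}}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Restate}[2]{\medskip\par\noindent{\bf #1} {\it #2}\par\medskip}

\begin{document}

\title{Degrees of divergence of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
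We determine the real numbers that occur as the degree of the divergence
function of a CAT(0) group. There is a CAT(0) group with divergence
$r^{\alpha+o(1)}$ exactly when $\alpha=1$, or $\alpha\ge2$ and $\alpha$ is the
limit of a computable sequence of rationals. Every such number is realized by
the fundamental group of a compact nonpositively curved square complex.

In particular, the gap between quadratic and cubic divergence, which is present
for right-angled Coxeter groups, disappears for cubulated groups. This answers
a question of Behrstock and Dru\c{t}u.
\end{abstract}

\maketitle

\section*{Introduction}
The divergence of a group records how long a path has to be in order to go
around a large ball. For a right-angled Coxeter group it can be read from the
presentation graph, and its degree, when finite, is an integer. Here we find
all the degrees that occur among CAT(0) groups. Apart from one known gap, the
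only restriction comes from the theory of computation.

\subsection*{Divergence and nonpositive curvature}
Gromov expected divergence to be linear or exponential in nonpositive
curvature~\cite{Gromov}. Gersten found a CAT(0) group with quadratic
divergence~\cite{Gersten}, and every positive integer degree was later obtained
by Macura~\cite{Macura} and by Behrstock--Dru\c{t}u~\cite{BD}. Dani--Thomas
obtained these degrees using right-angled Coxeter groups with triangle-free
presentation graphs~\cite{DT}.

Right-angled Coxeter groups are now well understood from this point of view.
Behrstock, Falgas-Ravry, Hagen and Susse~\cite{BFHS} showed that over a wide
range of densities a random graph has the property $\CFS$ (``constructed from
squares''), and deduced that the associated group has quadratic divergence. The
sharp threshold was found in~\cite{BFS}, and just below it the divergence is
cubic~\cite{BCF}. Nothing occurs in between: by work of
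Levcovitz~\cite{Levcovitz}, the divergence of a one-ended right-angled Coxeter
group is exponential or is a polynomial of integer degree.

For CAT(0) groups in general one gap is known. Such a group has linear
divergence or contains a Morse quasi-geodesic, by Kent--Ricks~\cite{KR} (see
also~\cite{PSZ,DSZ}), and a Morse quasi-geodesic forces at least quadratic
divergence~\cite{BD}. Thus:

\begin{thmi}[\cite{KR,BD}]
The divergence of a one-ended CAT(0) group is either linear or at least
quadratic.
\end{thmi}

Behrstock and Dru\c{t}u asked whether the divergence of a CAT(0) group can lie
strictly between two consecutive integer powers and, more generally, which
functions occur \cite[Questions 1.3 and 1.4]{BD}. The closest earlier results
are due to Brady and Tran. They obtained divergence $r^\alpha$, for a dense set
of $\alpha\ge2$, first for finitely presented groups~\cite{BT1} and then for
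finitely presented subgroups of CAT(0) groups~\cite{BT2}. Tran had found
individual geodesics in CAT(0) spaces with such divergence~\cite{Tran}. These
results do not give the divergence of a CAT(0) group.

\subsection*{The possible degrees}
The \emph{upper} and \emph{lower degree} of a one-ended group $G$ are the upper
and lower limits of $\log\Div_G(r)/\log r$. Both are quasi-isometry invariants.

\Restate{Theorem~\ref{thm:main} (Degrees of divergence).}{Let $\alpha$ be a
real number. There is a one-ended CAT(0) group with divergence
$r^{\alpha+o(1)}$ if and only if $\alpha\in\{1\}\cup[2,\infty)$ and $\alpha$ is
the limit of a computable sequence of rationals. The possible upper and lower
degrees are described in the same way, with upper and lower limits in place of
limits. In each case the group can be taken to be the fundamental group of a
compact nonpositively curved square complex.}

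So $2.01$, $e$ and $\pi$ are degrees of CAT(0) groups, as are some
non-computable numbers. The proof also gives groups whose upper and lower
degrees differ. The statement is in the spirit of the results of
Brady--Bridson~\cite{BB} and Sapir--Birget--Rips~\cite{SBR} on Dehn functions,
and of Hochman and Meyerovitch~\cite{HM,Meyerovitch} on subshifts of finite
type.

\begin{remi}
The theorem concerns degrees. It does not classify divergence functions up to
equivalence, and it says nothing about superpolynomial divergence.
\end{remi}

\subsection*{The groups}
Our examples $G(h,n,k)$ depend on integers $h\ge1$ and $n\ge2$ and on a
function $k$ whose graph is drawn by a cellular automaton. The data $n,k$
determine a function $d(r)$ of logarithmic growth
(Definition~\ref{defn:drawable}). Throughout, $\lambda=13^{10}$.

\Restate{Theorems~\ref{thm:upper} and~\ref{thm:lower}.}{The group $G=G(h,n,k)$
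is one-ended, and
\[r^{h+1}\lambda^{d(r)}(\log r)^{-2}\ \preceq\ \Div_G(r)\ \preceq\
r^{h+1}\lambda^{d(r)}(\log r)^{2}.\]}

For instance, if $h=1$, $n=\lambda^2$ and $k(j)=j$, the divergence is $r^{5/2}$
up to logarithmic factors.

Here is the idea when $h=1$. In the Coxeter group of a $\CFS$ graph, one
network of product regions fills the group, and a detour around a ball of
radius $r$ costs about $r$ for each generator it passes. In our groups the
network fills only a distorted subgroup $M$ of infinite index. A generator of
$M$ costs $r$, while a change of coset costs $r^2$. To get below $r^3$, one
must be able to follow \emph{every} geodesic for a long time inside a single
nearby coset. We arrange this with a transitive action of $G$ in which $M$
fixes a point, and in which the ball of radius $d$ about that point contains a
set whose boundary is an exponentially small fraction of its size. A coset at
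distance $d$ from the geodesic makes the detour $\lambda^d$ times longer, but
rarely has to be changed. Balancing the two effects gives the degree.

Several ingredients are borrowed. The long relators follow Rips's
construction~\cite{Rips}, in the right-angled form due to Wise~\cite{Wise}. The
square relators and the way they are used for upper bounds come from the theory
of thick groups~\cite{BDM,BD} and from Macura's examples~\cite{Macura}. Turning
partial bijections into permutations, and intersecting their domains by
commutators, are standard devices for topological full groups;
see~\cite{Nekrashevych}.

\subsection*{Organization of the paper}
Section~\ref{sec:definitions} fixes terminology. In Section~\ref{sec:degrees}
we deduce Theorem~\ref{thm:main} from the two bounds above. The action is built
in Section~\ref{sec:action} and the groups in Section~\ref{sec:groups}. The
bounds are proved in Section~\ref{sec:divergence}.

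\section{Definitions}\label{sec:definitions}

\begin{conv}
Balls are open and $0\in\N$. Permutations act on the right, and partial maps
are composed from left to right. We write $\phi\subset\psi$ if $\psi$ extends
$\phi$. The letters $C$ and $\eps$ denote positive constants which may change
from line to line and may depend on the group or action under discussion. We
write $F\preceq F'$ if $F(r)\le CF'(Cr+C)+Cr+C$ for all large $r$.
\end{conv}

\begin{defn}[Divergence]
Fix a Cayley graph of a finitely generated group $G$. Given vertices $a,b,c$,
put $\rho=\dist(c,\{a,b\})$ and take the least length of a path from $a$ to $b$
that avoids $B(c,\rho/2-2)$. The supremum of these lengths over all triples
with $\dist(a,b)\le r$ is $\Div_G(r)$.
\end{defn}

If $G$ is one-ended, this function is finite. Its class under the equivalence
defined by $\preceq$ is a quasi-isometry invariant, and does not change when
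$\frac12$ is replaced by a smaller positive constant or $2$ by a larger one
\cite[Lemma 3.4 and Corollary 3.12]{DMS}.

A square complex is \emph{nonpositively curved} if every embedded cycle in a
vertex link has length at least $2\pi$. We use the following standard facts
about a CAT(0) square complex with the path metric on its $1$--skeleton;
see~\cite{BH,WiseBook}.
\begin{itemize}
\item A connected subcomplex $Y$ is convex if it contains each square of which
it contains two adjacent sides. Each vertex $c$ then has a \emph{gate}
$c'\in Y$, with $\dist(c,y)=\dist(c,c')+\dist(c',y)$ for all $y\in Y$.
\item A hyperplane separates the vertices into two convex halfspaces. Two
hyperplanes cross in at most one square, and no three cross pairwise.
\item The distance from a vertex $c$ takes values $\rho,\rho+1,\rho+2,\rho+1$
around each square. At most two edges at a vertex lead towards $c$, and if
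there are two then they span a square.
\end{itemize}

\begin{defn}[Drawable function]\label{defn:drawable}
A coloring $\chi_0$ of $\{(j,i)\in\N^2:i\le j\}$ with finitely many colors is
\emph{local} if, for $j\ge1$, the color of $(j,i)$ is a fixed function of the
colors of $(j-1,i-1)$ and $(j-1,i)$. Here points outside the triangle are given
an extra color. A function $k\colon\N\to\N$ with $k(0)=0$ and increments in
$\{0,1\}$ is \emph{drawable} if, for some local coloring, $\chi_0(j,i)$
determines the sign ($-$, $0$ or $+$) of $k(j)-i$. Given such a $k$ and an
integer $n\ge2$, put
\[K(d)=\max\{k(j):j+k(j)\le d\},\qquad
d(r)=\max\{d\in\N:\lambda^dn^{K(d)}\le r\}.\]
\end{defn}

The increments of $K$ also lie in $\{0,1\}$. Hence $d(r)$ takes every value in
$\N$, and for $d=d(r)$ we have
\begin{equation}\label{eq:balance}
\frac{r}{\lambda n}\le\lambda^dn^{K(d)}\le r.
\end{equation}

\section{Degrees of CAT(0) groups}\label{sec:degrees}

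In this section we assume Theorems~\ref{thm:upper} and~\ref{thm:lower}. What
remains is to supply enough drawable functions.

\begin{lem}\label{lem:machine}
Let $T\ge1$ be an integer and $(\theta_m)$ a computable sequence of rationals
in $[0,1]$. There is a drawable $k$ for which $d/K(d)$ has the same upper and
lower limits as $5+T\theta_m$.
\end{lem}

\begin{proof}
We start with a multitape Turing machine that prints one bit at each step. It
works in stages, the $m$th of which ends at step $t_m$. During stage $m$ it
reads back and forth a stored binary word $V_m$, in which the proportion of
ones is $\theta_m$, and prints what it reads. Meanwhile it prepares $V_{m+1}$
on other tapes, and then waits long enough that
$t_m\ge m(t_{m-1}+|V_{m+1}|)$.

A one-tape machine, started on a blank two-sided tape, can simulate the $i$th
step in $4i+O(1)$ moves by sweeping across the cells $[-i,i]$ once in each
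direction. Let it keep the last printed bit in its state. Write $\eta_a$ for
the bit kept after $a$ moves, and $\bar\eta_a$ for the mean of
$\eta_0,\dots,\eta_{a-1}$. If move $a$ belongs to step $i$, then $\bar\eta_a$
is within $o(1)$ of the mean of the first $i$ printed bits taken with weights
$1,\dots,i$. By the choice of $t_m$, during stage $m$ this is within $o(1)$ of
a number between $\theta_{m-1}$ and $\theta_m$, and at the end of the stage it
is $\theta_m+o(1)$. So $\bar\eta_a$ and $\theta_m$ have the same upper and
lower limits.

Use the coordinates $(a,b)=(i,j-i)\in\N^2$, in which the color of a point may
depend on its left and lower neighbors. Record at $(a,b)$ the content of cell
$b-a$ after $a$ moves, together with the state if the head is there. This
record is determined by those at $(a-1,b)$, $(a-1,b-1)$ and $(a-1,b-2)$. We
therefore get a local coloring by letting each point also hold the records of
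the two points below it. In column $a$ the head is at height at most $2a$, and
we copy $\eta_a$ from there to all higher points of the column.

Consider the lattice path from the origin which, in column $a$, takes
$3+T\eta_a$ steps up and then one step to the right. It enters column $a$ at
height $a(3+T\bar\eta_a)\ge2a$, where $\eta_a$ is available. We can thus also
record, by a local rule, whether a point is below, on or above the path, and
for a point on the path how many steps have been taken in its column.

Let $k(j)$ be the column of the path after $j$ steps. We have shown that $k$ is
drawable. When $k(j)$ first equals $a$, we have $j+k(j)=a(5+T\bar\eta_a)$.
Hence $d/K(d)=5+T\bar\eta_{K(d)}+o(1)$, and $K$ takes every value in $\N$.
\end{proof}

\begin{prop}\label{prop:realize}
Let $h\ge1$ be an integer and $(\alpha_m)$ a computable sequence of rationals
in a compact subinterval $I$ of $(h+1,h+2)$. For suitable $n$ and $k$, the
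upper and lower degrees of $G(h,n,k)$ are $\limsup\alpha_m$ and
$\liminf\alpha_m$.
\end{prop}

\begin{proof}
By Theorems~\ref{thm:upper} and~\ref{thm:lower} and by \eqref{eq:balance}, with
$d=d(r)$,
\[\frac{\log\Div_G(r)}{\log r}=F\Big(\frac d{K(d)}\Big)+o(1),\qquad
F(x)=h+1+\frac{x\log\lambda}{x\log\lambda+\log n}.\]
The function $F$ is continuous, increasing and computable. Choose $n$ so large
that $F(5)<\min I$, and then $T$ so large that $F(5+T)>\max I$. Compute
rationals $\theta_m\in[0,1]$ with $|F(5+T\theta_m)-\alpha_m|<1/m$, and apply
Lemma~\ref{lem:machine}.
\end{proof}

\begin{thm}[Degrees of divergence]\label{thm:main}
Let $\alpha$ be a real number. There is a one-ended CAT(0) group with
divergence $r^{\alpha+o(1)}$ if and only if $\alpha\in\{1\}\cup[2,\infty)$ and
$\alpha$ is the limit of a computable sequence of rationals. The possible upper
and lower degrees are described in the same way, with upper and lower limits in
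place of limits. In each case the group can be taken to be the fundamental
group of a compact nonpositively curved square complex.
\end{thm}

\begin{proof}
Let $G$ be a one-ended CAT(0) group. By the theorem of~\cite{KR,BD} quoted in
the introduction, each of its degrees is $1$ or at least $2$. In computing
$\Div_G(r)$ we may take $a=1$. We may also take $\rho\le r$, since otherwise a
geodesic avoids the ball. This leaves finitely many triples. For each of them
an avoiding path exists, and a shortest one can be found because $G$ has
solvable word problem. So $\Div_G$ is computable, and $\log\Div_G(r)/\log r$
can be computed to within $1/r$. This proves necessity.

Conversely, $\alpha=1$ is realized by $\mathbb Z^2$. The integers $\alpha\ge2$
are realized by the commutator subgroups of the Coxeter groups of~\cite{DT},
which act freely and cocompactly on CAT(0) square complexes. Otherwise
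$\alpha\in(h+1,h+2)$ for some $h\ge1$. Choose a compact interval
$I\subset(h+1,h+2)$ with rational endpoints that contains $\alpha$. Replace
each term of the given sequence by the nearest point of $I$, and apply
Proposition~\ref{prop:realize} and Lemma~\ref{lem:npc}.
\end{proof}

\section{An action with large almost invariant sets}\label{sec:action}

Fix $n\ge2$, a drawable function $k$, and a local coloring $\chi_0$ that draws
it. To the $j$th row of the triangle we attach a stack with room for $k(j)$
symbols. The row may be changed only when the stack is empty.

\begin{defn}[Sites, moves]
A \emph{site} is a triple $x=(j,i,u)$, with $i,j\in\N$ and $u$ a word over
$\{1,\dots,n\}$, such that either $u=\emptyset$ and $i\le j$, or
$u\ne\emptyset$ and $i+|u|\le k(j)$. Its \emph{height} is $f(x)=j+|u|$ and its
\emph{slack} is $k(j)-i-|u|$. The \emph{root} $x_0=(0,0,\emptyset)$ is the only
site of height $0$. The \emph{moves} are the following partial bijections,
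where $1\le b\le n$. Each is defined whenever source and target are both sites.
\begin{align*}
q_0&\colon(j,i,\emptyset)\mapsto(j+1,i,\emptyset),&
q_1&\colon(j,i,\emptyset)\mapsto(j+1,i+1,\emptyset),\\
p_{b,0}&\colon(j,i,u)\mapsto(j,i,ub),&
p_{b,1}&\colon(j,i,u)\mapsto(j,i-1,ub),\\
t&\colon(j,i,u)\mapsto(j,i+1,u).
\end{align*}
The moves other than $t$ raise the height by one, and we call them
\emph{rising}. If $x'\mu=x$ for a rising move $\mu$, then $x'$ is a
\emph{parent} of $x$.
\end{defn}

A site other than the root has one or two parents. Its \emph{first} parent is
the one with the larger value of $i$. If there is a second parent, then $t$
takes it to the first, and
\begin{equation}\label{eq:second}
t\,q_0\subset q_1,\qquad t\,p_{b,1}\subset p_{b,0}.
\end{equation}
Whenever $xt$ is defined, $x$ and $xt$ have a common parent, and passing
through it gives an instance of
\begin{equation}\label{eq:t}
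q_0^{-1}q_1\subset t,\qquad p_{b,1}^{-1}p_{b,0}\subset t.
\end{equation}

\begin{defn}[Color, type, test]
The \emph{color} $\chi(x)$ records whether $u$ is empty, its last symbol if it
is not, whether $i=0$, and the sign of the slack. If $u=\emptyset$, it also
records $\chi_0(j,i)$ and whether $i=j$. The \emph{type} of $x$ is the set of
pairs $(\mu,\chi(x'))$ with $\mu$ rising and $x'\mu=x$. A \emph{test} is the
identity map of a union of type classes.
\end{defn}

\begin{lem}\label{lem:type}
If $x\ne x_0$ and the type of $x$ is contained in that of $y$, then $x$ and $y$
have the same type and the same color. The identity map of a color class, and
that of the domain or range of a move, are tests.
\end{lem}

\begin{proof}
If $x$ has two parents, the types are equal. If $x$ has one parent, then
$u=\emptyset$ and $i\in\{0,j\}$. This can be seen from the move and the color
of the parent, so $y$ also has only one parent.

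It remains to see that the type determines the color. For $u=\emptyset$ this
holds because $\chi_0$ is local and determines the sign of the slack. For
$u\ne\emptyset$ the moves give the last symbol $b$, the parent under $p_{b,0}$
has the same $i$, and the parent under $p_{b,1}$ has the same slack. Finally,
the color of a site determines which moves and inverse moves are defined there.
\end{proof}

\begin{defn}[The action]
Let $\PP$ be the finite set consisting of the partial bijections $e\mu$ and
their inverses, where $e$ is a test and $\mu$ is a move or the identity. Let
$\Sigma$ be the set of pairs $(x,l)$ with $x$ a site and $l\in\{1,\dots,5\}$ a
\emph{layer}. Put $f(x,l)=f(x)$ and $o=(x_0,1)$.

For $\phi\in\PP$ and layers $l\ne l'$, let $\tau_{ll'}(\phi)$ be the involution
of $\Sigma$ that exchanges $(x,l)$ with $(x\phi,l')$ for each $x\in\dom\phi$
and fixes all other points. Let $S$ be the finite set of these involutions. Let
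$\RR$ be the set of nonempty positive words over $S$, of length at most $14$,
that act trivially on $\Sigma$.
\end{defn}

Note that $\tau_{ll'}(\phi)=\tau_{l'l}(\phi^{-1})$, and that an element of $S$
changes heights by at most one.

\begin{lem}\label{lem:action}
Let $d\in\N$.
\begin{enumerate}[(i)]
\item The number $V(d)$ of points of $\Sigma$ of height at most $d$ satisfies
$V(d)\le10(d+1)^2n^{K(d)}$.
\item There is a nonempty set $\Phi_d$ of points of height at most $d$ such
that each $s\in S$ sends at most a fraction $(d+1)n^{-K(d)}$ of $\Phi_d$
outside $\Phi_d$.
\item Some positive word $g_0$ over $S$ has no finite orbit on $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $j_0$ be the largest integer with $j_0+k(j_0)\le d$, so that $K(d)=k(j_0)$.
Consider a site $(j,i,u)$ of height at most $d$. If $j\le j_0$, then
$|u|\le k(j)\le K(d)$. If $j>j_0$, then $|u|\le d-j_0-1<k(j_0+1)\le K(d)+1$. So
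$|u|\le K(d)$ in both cases, and (i) follows.

For (ii), let $\Phi_d$ consist of all points whose site has $j=j_0$. There are
at least $5n^{K(d)}$ of them, and only the $5(j_0+1)$ with $u=\emptyset$ can
leave.

For (iii), note that the moves $q_0,p_{1,0},\dots,p_{n,0}$ make the set of
sites into a forest whose components are all infinite. Let $s_1,\dots,s_m$ list
the involutions $\tau_{12}(\mu)$ for these moves $\mu$, together with
$\tau_{l,l+1}(\mathrm{id})$ for $1\le l\le4$. The pairs that they exchange are
the edges of a forest on $\Sigma$, again with infinite components, and each
edge belongs to just one $s_i$. Put $g_0=s_1\cdots s_m$.

A finite orbit of $g_0$ gives a periodic walk in this forest, in which the
$s_i$ are applied in cyclic order. Suppose the walk is at $\xi$ just before an
application of $s_i$. We claim that at some time it is at $\xi$ just after an
application of $s_i$. This is clear if $s_i$ fixes $\xi$. Otherwise the walk
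crosses an edge, and it must later cross that edge back. By the claim, every
$s_i$ is applied at $\xi$, so the walk visits all neighbors of $\xi$. It
therefore visits a whole component, which is impossible.
\end{proof}

We now show that the relations $\RR$ suffice to rebuild the action efficiently
from the root. An \emph{edge} is a pair $(\xi,s)\in\Sigma\times S$, regarded as
running from $\xi$ to $\xi s$. A \emph{root edge} is one with both ends at
height $0$. If $x=x'\mu$ has first parent $x'$, then for each layer $l$ the
edge from $(x',l+1)$ to $(x,l)$ labelled $\tau_{l+1,l}(\mu)$ is a \emph{tree
edge}; here layers are read modulo $5$.

\begin{prop}\label{prop:cost}
Suppose each edge is given a cost in $[0,\infty]$, so that tree edges have cost
$0$ and root edges have finite cost. Suppose that in every closed path that
starts at a point $\xi$ and is labelled by a word of $\RR$, the cost of each
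edge is at most $C\lambda^{f(\xi)}$ plus the sum of the costs of the others.
Then there is $C'$ such that every edge $(\xi,s)$ has cost at most
$C'\lambda^{f(\xi)}$.
\end{prop}

\begin{proof}
There are three kinds of edges. If $x\in\dom\phi$, the edges labelled
$\tau_{ll'}(\phi)$ between $(x,l)$ and $(x\phi,l')$, in either direction, are
the \emph{$\phi$--arrows at $x$}. An edge labelled $\tau_{ll'}(\phi)$ at a
point of a third layer is an \emph{idle loop}. An edge labelled
$\tau_{ll'}(\phi)$ at $(x,l)$, with $x\notin\dom\phi$, is a \emph{blocked
loop}. Since $s^2\in\RR$, a bound for an arrow gives a bound for its reverse.

The words in the following four rules lie in $\RR$. In each rule the layers may
be permuted.

\smallskip\noindent\textbf{(A) Changing layers.} Let $x=x'\mu$ for a rising
move $\mu$, and let $e$ be the test with domain $\dom\mu$. Read the word
$\tau_{31}(\mu)\tau_{21}(\mu)\tau_{31}(\mu)\tau_{23}(e)$ from $(x',3)$. It
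bounds the arrow from $(x',3)$ to $(x,1)$ in terms of the arrow from $(x,1)$ to
$(x',2)$ and two edges over the site $x'$.

\smallskip\noindent\textbf{(B) Idle loops.} Let $x\in\dom\phi$, and read
$(\tau_{12}(\psi)\tau_{34}(\phi))^2$ from $(x,3)$. It bounds an idle loop at
$x$ in terms of $\phi$--arrows at $x$ and an idle loop at $x\phi$.

\smallskip\noindent\textbf{(C) Composition.} Let $\phi,\psi,\vartheta\in\PP$
with $\phi\psi\subset\vartheta$, and let $x\in U=\dom(\phi\psi)$. The word
$A=\tau_{12}(\phi)\tau_{23}(\psi)\tau_{13}(\vartheta)$ fixes $U\times\{1\}$ and
layers $4$ and $5$ pointwise. The word $B=(\tau_{14}(\phi)\tau_{45}(\psi))^2$
fixes all other points. So $A$ and $B$ commute. Writing their inverses as the
reversed words, we obtain a word $ABA^{-1}B^{-1}\in\RR$ of length $14$.

Read this word from $(x,1)$. The part $A$ returns to $(x,1)$ along a
$\phi$--arrow, a $\psi$--arrow and a $\vartheta$--arrow. The part $B$ visits
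$(x\phi,4)$, $(x\phi\psi,5)$, $(x\phi\psi,5)$ and $(x\phi,4)$. The part
$A^{-1}$ consists of idle loops, and $B^{-1}$ retraces $B$. This bounds the
$\vartheta$--arrows at $x$ in terms of the $\phi$--arrows at $x$, the
$\psi$--arrows at $x\phi$, and idle loops at $x\phi$ and $x\phi\psi$.

\smallskip\noindent\textbf{(D) Blocked loops.} Suppose $x\in\dom\phi$ and
$\dom\phi\cap\dom\psi=\emptyset$. Read $(\tau_{12}(\psi)\tau_{13}(\phi))^2$
from $(x,1)$. It bounds a blocked loop for $\psi$ at $x$ in terms of
$\phi$--arrows at $x$ and an idle loop at $x\phi$.

\smallskip
Let $E_d$ be the largest cost of an edge with both ends at height at most $d$.
Then $E_0<\infty$. For $d\ge1$ we bound the edges counted in $E_d$ but not in
$E_{d-1}$ in nine rounds, with $x$ ranging over the sites of height $d$.
\begin{enumerate}[(1)]
\item The arrows of the move from the first parent to $x$, by (A) and the tree
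edges.
\item The idle loops at $x$, by (B), with $x\phi$ the first parent.
\item The arrows of the move from the second parent to $x$, by (C) and
\eqref{eq:second}.
\item The $t$--arrows at $x$, by (C) and \eqref{eq:t}.
\item The $e\mu$--arrows that end at $x$, for $e$ a test and $\mu$ rising, by
(C).
\item For each parent $x'$, with $x'\mu=x$, the arrows at $x$ of
$(e\mu)^{-1}(e\mu)$, by (C). Here $e$ is the test for the color of $x'$. This
composite is the test for the sites whose type contains $(\mu,\chi(x'))$.
\item The arrows at $x$ of all tests defined at $x$, by (C). Indeed, by
Lemma~\ref{lem:type} the product of the one or two tests from round (6) is the
test for the type of $x$.
\item The $et$--arrows at $x$, for $e$ a test, by (C).
\item The blocked loops at $x$, by (D). If $\psi=(e\mu)^{-1}$ and $x$ is in the
range of $\mu$, take $\phi=(e'\mu)^{-1}$, where $e'$ is the test complementary
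to $e$. In every other case the test for the type of $x$ serves as $\phi$.
\end{enumerate}
Each new edge is bounded using at most $13$ edges that were bounded earlier.
Hence $E_d\le13^9E_{d-1}+C\lambda^d$. As $\lambda>13^9$, we conclude that
$E_d\le C\lambda^d$.
\end{proof}

For $\xi\in\Sigma$ we fix a positive word $\sigma_\xi$ over $S$ with
$o\sigma_\xi=\xi$, as follows. Let $\sigma_o$ be empty, let
$\sigma_{(x_0,l)}=\tau_{1l}(\mathrm{id})$ for $l\ne1$, and put
$\sigma_{\xi s}=\sigma_\xi s$ for each tree edge $(\xi,s)$. Then
$|\sigma_\xi|\le f(\xi)+1$. For an edge $e=(\xi,s)$, let $\langle e\rangle$ be
the free reduction of $\sigma_\xi s\sigma_{\xi s}^{-1}$. This word fixes $o$.
It is empty for a tree edge and has length at most $3$ for a root edge.

\section{The groups}\label{sec:groups}

Fix $h\ge1$, and let $N$ be a large integer. We define $G=G(h,n,k)$ by a finite
presentation.

\begin{defn}[Letters]
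Each generator has a \emph{level} in $\{0,\dots,h+1\}$. The letters of level
$h+1$ are the elements of $S$, one letter $w_e$ for each root edge $e$, and the
\emph{noise letters} $a_0,\dots,a_N$. Each letter $v\notin S$ of level $m\ge2$
has two \emph{children} $v',v''$, which are new letters of level $m-1$. There
is one letter $z$ of level $0$. Letters of level at most $h$ are
\emph{auxiliary}. Letters not in $S$ are \emph{cheap}, and $M$ is the subgroup
that they generate.
\end{defn}

\begin{defn}[Relators]
The \emph{short} relators are $v'v=vv''$, for each letter $v$ with children,
and $zy=yz$, for each letter $y$ of level $1$.

A \emph{long} relator is a cyclic concatenation of \emph{sides}. A side is a
word $a_iF^p\,\omega\,F^qa_j$ of length $19$, with $i,j\ge2$ and $p,q\ge1$.
Here $F\in\{a_0,a_1\}$ is the \emph{filler}, and the possibly empty word
$\omega$ is the \emph{payload}. There are two families of long relators.
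\begin{enumerate}[(a)]
\item Relators with five sides, only one of which has a payload. There is one
for each payload in the following list: the words of $\RR$; the words
$w_e^{-1}\langle e\rangle$, for root edges $e$; and the words
$sa_i^{-1}s^{-1}$, for $s\in S$ and $0\le i\le N$.
\item For each $s\in S$ and each auxiliary letter $y$, a relator with sides
numbered $0,\dots,2\lambda+1$. Side $0$ has payload $sy^{-1}s^{-1}$, the other
even sides have payload $y$, and the odd sides have none. These payloads are
centered in their sides.
\end{enumerate}
The filler is $a_0$, except in (b) when $y$ is a child of $a_0$, in which case
it is $a_1$. Consecutive sides meet at a \emph{corner}, where we read a
two-letter word in $a_2,\dots,a_N$. We require the words at all corners of all
long relators to be distinct. This can be arranged for large $N$, since there
are $O(N)$ corners and $(N-1)^2$ words.
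\end{defn}

Let $w_e$ act on $\Sigma$ as $\langle e\rangle$ does, and let noise and
auxiliary letters act trivially. Every relator then acts trivially. So $G$ acts
on $\Sigma$, and $M$ fixes $o$.

Let $X$ be the presentation complex. We call its $2$--cells \emph{tiles} or
\emph{polygons}, according as the relator is short or long. We make $X$ into a
square complex as follows. Halve every edge and cut each tile into four
squares. In each polygon, join the center to the midpoint of every side by a
\emph{spoke}, and fill the region between consecutive spokes with a
$19\times19$ grid. A tile then has angle $\pi/2$ at its four vertices. A
polygon has angle $\pi/2$ at its corners and $\pi$ at its other boundary
vertices.

\begin{lem}\label{lem:npc}
The square complex $X$ is compact and nonpositively curved.
\end{lem}

\begin{proof}
Cycles in the links of the new vertices have length at least $2\pi$, by
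construction. The link of the original vertex has one vertex for each end of
each letter, and its edges have length $\pi/2$ or $\pi$. It has no loops, since
the relators are cyclically reduced. The edges of length $\pi/2$ are as
follows.
\begin{itemize}
\item The initial end of a letter $v$ with children is joined to both ends of
$v'$, and its terminal end to both ends of $v''$.
\item Each end of $z$ is joined to each end of each letter of level $1$.
\item Each corner joins the terminal end of one of $a_2,\dots,a_N$ to the
initial end of one of these letters.
\end{itemize}
These edges form a simple graph. An end of level $m\in\{1,\dots,h\}$ has
exactly one neighbor of level $m+1$, and its other neighbors have level $m-1$.
The corner edges stay in level $h+1$ and form a bipartite graph. It follows
that there are no triangles.

An edge of length $\pi$ comes from two consecutive letters of one side, and one
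of these is a filler or lies in $S$. The ends of letters in $S$ meet no edge of
length $\pi/2$. Such edges join a filler only to its children, and a child
never stands next to it in a side. So no edge of length $\pi$ has the same
endpoints as an edge of length $\pi/2$. Hence every embedded cycle has length
at least $2\pi$.
\end{proof}

The description of the link has two further consequences. The loops given by
$a_0$ and by the auxiliary letters are local geodesics, so they generate
undistorted infinite cyclic subgroups. Also, the letters of levels $0$ and $1$,
with their short relators, form a locally convex subcomplex. Its fundamental
group $H$ is the product of $\mathbb Z$ and a free group. So each coset $gH$
spans a convex subcomplex of $\widetilde X$ that is the product of a line and a
tree without leaves. We call these subcomplexes \emph{hubs}.

For $g\in G$, let $\|g\|$ be the least length of a word in the cheap letters
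and their inverses that represents $g$. Put $\|g\|=\infty$ if $g\notin M$.

\begin{lem}\label{lem:schreier}
Let $\xi\in\Sigma$, and let $v$ be a letter of $S$, a noise letter or an
auxiliary letter, or the inverse of one of these. Then
$\|\sigma_\xi v\sigma_{\xi v}^{-1}\|\le C\lambda^{f(\xi)}$.
\end{lem}

\begin{proof}
It is enough to treat positive letters. For $s\in S$, the relators express
$sa_is^{-1}$ as a word in at most $95$ noise letters. For $y$ auxiliary, they
express $sys^{-1}$ as a word in $\lambda$ copies of $y$ and boundedly many
noise letters. As $95<\lambda$, we get
$\|\sigma v\sigma^{-1}\|\le C\lambda^{|\sigma|}$ whenever $\sigma$ is a
positive word over $S$ and $v$ is a noise or auxiliary letter. This proves the
lemma for such $v$.

Give each edge $e$ the cost $\|\langle e\rangle\|$. Tree edges have cost $0$.
Root edges have finite cost, by the relators that contain the $w_e$. Along a
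closed path at $\xi$ labelled by $\omega\in\RR$, the product of the elements
$\langle e\rangle$ is $\sigma_\xi\omega\sigma_\xi^{-1}$. In $G$, the word
$\omega$ equals a word of length at most $95$ in the noise letters and their
inverses. Hence $\|\sigma_\xi\omega\sigma_\xi^{-1}\|\le C\lambda^{f(\xi)}$, and
Proposition~\ref{prop:cost} applies.
\end{proof}

\section{Divergence of $G$}\label{sec:divergence}

We measure distances in the $1$--skeleton of the square complex $\widetilde X$.
It contains the Cayley graph of $G$, with its edges halved, and the inclusion
is a quasi-isometry.

\begin{thm}\label{thm:upper}
The group $G$ is one-ended, and
$\Div_G(r)\preceq r^{h+1}\lambda^{d(r)}(\log r)^2$.
\end{thm}

We first find what it costs to pass each letter while avoiding a ball. Let
$R\ge1$ be an integer. Given a vertex $c$, a \emph{port} at $g\in G$ is a
vertex of the hub of $gH$ that lies within distance $R$ of $g$ and outside
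$B(c,R)$. There is always a port on the $z$--line through $g$, as this line is
convex. Let $\Delta_R(g)$ be the least number such that, for every $c$, every
port at $1$ is joined to every port at $g$ by a path outside $B(c,R)$ of length
at most $\Delta_R(g)$. By translation,
\[\Delta_R(g^{-1})=\Delta_R(g),\qquad\Delta_R(gg')\le\Delta_R(g)+\Delta_R(g').\]

\begin{lem}\label{lem:letters}
We have $\Delta_R(v)\le CR^h$ for each cheap letter $v$, and
$\Delta_R(s)\le CR^{h+1}$ for each $s\in S$.
\end{lem}

\begin{proof}
Let $(x_1,x_2)$ and $(x_1',x_2')$ be vertices of one hub, both outside
$B(c,R)$, where the first coordinate lies in the line. Let $(c_1,c_2)$ be the
gate of $c$. Move $x_1$ and $x_1'$ by $R$ steps away from $c_1$, to $y_1$ and
$y_1'$. Move $x_2'$ by $R$ steps away from $c_2$, to $y_2$. The path through
\[(x_1,x_2),\ (y_1,x_2),\ (y_1,y_2),\ (y_1',y_2),\ (y_1',x_2'),\ (x_1',x_2')\]
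avoids $B(c,R)$, and its length exceeds the distance between its ends by at
most $6R$. Hence
\begin{equation}\label{eq:hub}
\Delta_R(g)\le\dist(1,g)+8R\qquad\text{for }g\in H.
\end{equation}

Next suppose that $ug=gv$, where $u$ generates an undistorted infinite cyclic
subgroup. There is an integer $C$, depending on $u$ and $g$, such that one of
the points $p=u^{\pm CR}$ is at distance at least $R+\dist(1,g)$ from $c$. A
geodesic from $p$ to $pg=gv^{\pm CR}$ then avoids $B(c,R)$, and each of its
ends is a port at itself. Therefore
\begin{equation}\label{eq:ladder}
\Delta_R(g)\le\Delta_R(u^{CR})+\dist(1,g)+\Delta_R(v^{CR}).
\end{equation}

Apply this to the relation $v'v=vv''$. By \eqref{eq:hub}, we get
$\Delta_R(v)\le CR$ for cheap letters of level at most $2$. By induction,
$\Delta_R(v)\le CR^{m-1}$ for cheap letters of level $m\ge2$. For $s\in S$,
apply \eqref{eq:ladder} with $g=s$, $v=a_0$ and $u=sa_0s^{-1}\in M$.
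\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:letters}, $\Delta_R$ is finite. So any two elements of $G$
outside a ball can be joined outside it, and the infinite group $G$ is
one-ended. When $\rho\ge r$ in the definition of divergence, a geodesic avoids
the ball. It thus suffices to bound $\Delta_R(g)$ when $R\le r$ and
$\dist(1,g)\le r$.

Use the relators to eliminate the $w_e$, and write $g=v_1\cdots v_m$ with
$m\le Cr$ and each $v_i$ as in Lemma~\ref{lem:schreier}. Let $d=d(r)$, and take
$\Phi_d$ from Lemma~\ref{lem:action}. For each $i$, choose a permutation
$\hat v_i$ of $\Phi_d$ that agrees with $v_i$ at every point which $v_i$ keeps
in $\Phi_d$.

Choose $\xi_0\in\Phi_d$ uniformly at random and put $\xi_i=\xi_{i-1}\hat v_i$.
Call $i$ a \emph{break} if $\xi_i\ne\xi_{i-1}v_i$. Each $\xi_i$ is uniformly
distributed. By Lemma~\ref{lem:action}(ii) and \eqref{eq:balance}, the expected
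number of breaks is at most
\[m(d+1)n^{-K(d)}\le C(d+1)\lambda^d.\]
Fix $\xi_0$ for which the number of breaks satisfies this bound. We have
\[g=\sigma_{\xi_0}^{-1}\,\prod_{i=1}^m
\big(\sigma_{\xi_{i-1}}v_i\sigma_{\xi_i}^{-1}\big)\ \sigma_{\xi_m}.\]
If $i$ is not a break, then the $i$th factor is a product of at most
$C\lambda^d$ cheap letters and their inverses, by Lemma~\ref{lem:schreier}.
Each factor at a break, and each of the two outer factors, has length at most
$2d+3$. Lemma~\ref{lem:letters} now gives
\[\Delta_R(g)\le Cr\lambda^dR^h+C(d+1)^2\lambda^dR^{h+1}
\le Cr^{h+1}\lambda^d(\log r)^2.\qedhere\]
\end{proof}

We turn to the matching lower bound.

\begin{thm}\label{thm:lower}
We have $\Div_G(r)\succeq r^{h+1}\lambda^{d(r)}(\log r)^{-2}$.
\end{thm}

The proof has two parts. We fill the loop formed by a periodic geodesic and a
detour with a disc diagram. First we show that each polygon near the center of
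the ball accounts for about $r^h$ of the length of the detour. Then we use the
action on $\Sigma$ to find many such polygons.

Take $g_0$ from Lemma~\ref{lem:action}(iii), and consider the line through $1$
labelled by the powers of $g_0z$. Of any two consecutive letters on it, at
least one lies in $S$. By the description of the link, the line is therefore
convex. Let $L$ be a segment of it, centered at $1$, that consists of $2r$
letters, where $r$ is large. Let $\gamma$ be a path in the Cayley graph between
the ends of $L$ that avoids $B(1,R)$, where $R\ge\eps r$ is an integer. We must
bound the length of $\gamma$ from below.

Let $D$ be a van Kampen diagram of least area bounded by $L$ and $\gamma$,
subdivided into squares. The link of an interior vertex of $D$ immerses in a
link of $X$, so $D$ is a planar CAT(0) square complex. The segment $L$ is
convex in $D$. Write $|v|$ for the distance in $D$ from the midpoint of $L$ to
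$v$, extended affinely over squares, and put $D_\rho=\{|v|\le\rho\}$. We say
that an edge at $v$ goes \emph{up} or \emph{down} according as $|\cdot|$
increases or decreases along it. Let $P(\rho)$ be the number of polygons
contained in $D_\rho$.

The hyperplanes of $D$ are arcs with both ends on the boundary, and we call
them \emph{curves}. As $L$ is a geodesic, every curve has an end on $\gamma$.

A vertex with $|v|<R$ is not on $\gamma$. Its \emph{excess} $\kappa(v)\ge0$ is
the number of squares at $v$, minus $4$ if $v$ is interior and minus $2$ if
$v\in L$. The center of a polygon has positive excess.

\begin{lem}\label{lem:excess}
We have $\length(\gamma)\ge\sum_{|v|<R}\kappa(v)(R-|v|)$.
\end{lem}

\begin{proof}
Call an edge going up from $v$ to $v'$ \emph{free} if it lies in two squares
and $v$ is the lowest vertex of both. In that case it is the only edge going
down from $v'$, since a second one would span with it a square whose highest
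vertex is $v'$. So $v'$ is the gate of the midpoint of $L$ in the halfspace
beyond this edge. Thus distinct free edges are dual to distinct curves, and
there are at most $\length(\gamma)$ free edges.

Let $|v|<R$. An edge at $v$ is free and goes up unless it goes down, is next to
a downward edge in the link of $v$, or lies in $L$. An interior vertex has one
downward edge or two adjacent ones, and a vertex of $L$ has no downward edge
outside $L$. Hence at least $\kappa(v)$ free edges go up from $v$.

If $v$ is itself the top of a free edge, then $v\notin L$, because the downward
edge at a vertex of $L$ lies in only one square. So $v$ is interior and has a
single downward edge, and $\kappa(v)+1$ free edges go up from it. By induction
on $\rho<R$, at least $\sum_{|v|\le\rho}\kappa(v)$ free edges go up from the
vertices at distance $\rho$. Now sum over $\rho$.
\end{proof}

To obtain higher powers of $R$ we use a theorem of Fox and Pach~\cite{FP}:
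\emph{for each $t$ there is $c_t$ such that any intersection graph of $m$ arcs
in the plane that has no $K_{t,t}$ subgraph has at most $c_tm$ edges.}

\begin{lem}\label{lem:weight}
Let $\rho_0=R/2^{h+1}$. Then $\length(\gamma)\ge\eps R^hP(\rho_0)$.
\end{lem}

\begin{proof}
In a tile, a curve joins two letters of the same level. In a polygon, a curve
crosses one spoke and ends on the two neighboring sides, at equal distances
from their midpoints. Auxiliary letters occur in polygons only at the midpoints
of the even sides in family (b), and there all even sides carry the same one.
So all letters met by a curve have the same level, which we call the level of
the curve.

Two curves that cross in a tile have levels differing by one. In a polygon, a
curve of level at most $h$ crosses only curves of level $h+1$. A curve of level
$h+1$ crosses lower curves in at most the middle two of its $38$ squares in
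that polygon. Call a square \emph{$m$--heavy} if both its curves have level at
least $m$. We have shown that, of any three consecutive squares along a curve
of level at least $m$, one is $(m-1)$--heavy. Let $Q_m(\rho)$ be the number of
$m$--heavy squares in $D_\rho$. Each polygon contains an $(h+1)$--heavy square,
so $Q_{h+1}(\rho)\ge P(\rho)$.

We next locate the $2$--heavy squares. Such a square lies in a polygon, or in a
tile whose letters have levels $m\ge3$ and $m-1$. In the second case, let $v$
be the vertex of the tile that lies in the square. Suppose that $v$ is interior
and on no polygon. The link of $v$ maps to an immersed cycle of edges of length
$\pi/2$ in the link of $X$. This cycle passes from level $m$ to level $m-1$,
and must then continue to levels $m-2$ and $m-3$. So it has more than four
edges.

Letters of $S$ occur only in polygons, so every original vertex of
$L\cap D_{R/2}$ is on a polygon. Hence each $2$--heavy square in $D_{R/4}$ lies
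in a polygon, has a vertex on a polygon, or has a vertex of positive excess.
Polygons have bounded size, and a vertex $v$ lies in at most $4+\kappa(v)$
squares. It follows that
\begin{equation}\label{eq:heavy}
Q_2(R/4)\le C\sum_{|v|\le R/2}\kappa(v).
\end{equation}

We claim that, for some $t$ depending only on $G$, the intersection graph of
the curves of level at least $2$ has no $K_{t,t}$. In a $K_{t,t}$, the curves
on each side are pairwise disjoint. The four outermost curves bound a geodesic
quadrilateral with four right angles. This is a Euclidean rectangle
\cite[Theorem II.2.11]{BH}, so every vertex inside it is an interior vertex of
$D$ of degree $4$. Two middle curves cross in a $2$--heavy square at distance
at least $t/2-2$ from its sides. By the discussion above, a vertex of degree at
least $5$ lies within bounded distance of that square. This is a contradiction
for large $t$, and proves the claim.

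Let $3\le m\le h+1$ and $\rho_0\le\rho\le R/8$. By the claim and the theorem of
Fox and Pach, at least $\eps Q_m(\rho)$ curves of level at least $m$ meet
$D_\rho$. Each of them continues to $\gamma$, and so runs through at least
$\rho/2$ consecutive squares of $D_{2\rho}$. Since a square lies on only two
curves,
\[Q_{m-1}(2\rho)\ge\eps\rho\,Q_m(\rho).\]
Applying this $h-1$ times gives $Q_2(R/4)\ge\eps R^{h-1}P(\rho_0)$. The lemma
now follows from \eqref{eq:heavy} and Lemma~\ref{lem:excess}.
\end{proof}

\begin{lem}\label{lem:count}
Let $P=P(\rho_0)$. For every $d\ge1$, either $P\ge\eps R\lambda^d$ or
$1+P/R\ge\eps R/V(d)$.
\end{lem}

\begin{proof}
Polygons have bounded diameter. By averaging, there is
$\rho\in\frac12+\N$, between $\rho_0/2$ and $3\rho_0/4$, such that the level
set $\Lambda=\{|v|=\rho\}$ meets at most $CP/R$ polygons.

The set $\{|v|<\rho\}$ is connected. So is $\{|v|>\rho\}$, because every vertex
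not on $\gamma$ has an upward edge. As $D$ is simply connected, $\Lambda$ is
connected, and so it is an arc or a circle. It meets each polygon in boundedly
many segments. Between these segments it runs through chains of tiles. All
edges of a tile are cheap, so the original vertices of such a chain map into
one left coset of $M$. Therefore the original vertices of all tiles and
polygons that meet $\Lambda$ map into cosets
\[g_1M,\dots,g_JM,\qquad J\le C(1+P/R).\]

For an original vertex of $D$ that maps to $x\in G$, put
$f_i(x)=f(o\,g_i^{-1}x)$. This vanishes on $g_iM$, since $M$ fixes $o$. It is
constant along noise and auxiliary edges, and changes by at most one along an
edge labelled by a letter of $S$.

There are at least $\eps R$ edges labelled $z$ in $L\cap D_{\rho_0/2}$. Their
terminal vertices are distinct powers of $g_0z$. As $z$ acts trivially on
$\Sigma$ and $g_0$ has no finite orbit, for each $i$ they give distinct points
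$o\,g_i^{-1}x$. So $f_i\le d$ on at most $V(d)$ of these edges. If $JV(d)$ is
more than half their number, the second alternative holds. We may thus assume
that at least $\eps R$ of them are \emph{high}, meaning that $f_i>d$ on them
for every $i$.

Define a subcomplex $Z$ of $D$ as follows. In each tile that contains $z$, take
the segment joining the midpoints of its two $z$--edges. In each polygon that
contains $z$, take the $\lambda+1$ spokes leading to its $z$--edges. No two of
these spokes are consecutive, and $Z$ crosses each $z$--edge at right angles.
So each component of $Z$ is a convex tree. It meets the convex segment $L$ in
at most one point, and its other leaves are on $\gamma$.

Follow $Z$ away from the midpoint of a high edge. Each $f_i$ is constant on the
vertices of a tile crossed by $Z$, and varies by at most one on the vertices of
a polygon crossed by $Z$. So, as long as we have entered at most $d$ polygons,
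every $f_i$ is positive on all vertices of the current cell. That cell is
therefore disjoint from $\Lambda$. In particular we remain in $\{|v|<\rho\}$
and cannot reach a leaf.

At each polygon there are $\lambda$ ways to continue. Hence the component of
$Z$ passes through at least $\lambda^{d-1}$ polygons of $D_\rho$. Different
high edges lie on different components, and a polygon meets at most one
component. This gives $P\ge\eps R\lambda^{d-1}$, which is the first
alternative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $d=d(r)$ in Lemma~\ref{lem:count}. By Lemma~\ref{lem:action}(i) and
\eqref{eq:balance},
\[\frac{R}{V(d)}\ge\frac{\eps\lambda^d}{(d+1)^2},\]
and the right-hand side tends to infinity with $r$. So both alternatives give
$P(\rho_0)\ge\eps r\lambda^d(\log r)^{-2}$. By Lemma~\ref{lem:weight},
\[\length(\gamma)\ge\eps\,r^{h+1}\lambda^{d(r)}(\log r)^{-2}.\qedhere\]
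\end{proof}

\begin{rem}
We do not know whether the logarithmic factors in Theorems~\ref{thm:upper}
and~\ref{thm:lower} can be removed. Nor do we know whether the groups
$G(h,n,k)$ can be made virtually special. If they can, then every degree in
Theorem~\ref{thm:main} already occurs among convex-cocompact subgroups of
right-angled Coxeter groups.
\end{rem}

\end{document}
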